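# The critical exponent for the nondivergence Harnack inequality, and the size of the Krylov–Safonov constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $a_{ij}\partial_{ij}u=0$ with ellipticity ratio in $L^p$. In dimension $d\ge3$ we prove that the Harnack inequality holds for $p>d(d-1)$ and fails for $p<d(d-1)$. This disproves Bowman's conjecture that the threshold is $d-1$. In the plane, the inequality holds exactly when $p\ge1$. The same construction determines, up to logarithms in the exponent, the constants in the Krylov–Safonov theorem: for $d\ge3$ and constant ellipticity ratio $K$, the optimal Harnack constant is $\exp(K^{d-1+o(1)})$ and the optimal Hölder exponent is $\exp(-K^{d-1+o(1)})$.

## 1. Introduction

Let $K\ge1$ be a continuous function on a domain in $\mathbb R^d$. A continuous function $u$ is a *$K$-supersolution* if
$$\operatorname{tr}(D^2u)^+\le K(x)\operatorname{tr}(D^2u)^-$$
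in the viscosity sense. It is a *$K$-solution* if both $u$ and $-u$ are $K$-supersolutions. These are the Pucci inequalities of [3], with $\lambda=1/K$. Every classical solution of $a_{ij}\partial_{ij}u=0$ with $I\le a\le KI$ is a $K$-solution.

### Previous results

For $K\in L^p$, Armstrong and Smart [1] proved decay of oscillation when $p\ge d$. Bowman [3] proved a logarithmic weak Harnack inequality for $p>d-1$, and the Harnack inequality for
$$p>\tfrac{d-1}{2}\big(d+2+\sqrt{d(d+4)}\big).$$
He showed that both fail for $p<d-1$ when $d\ge3$, and conjectured that the Harnack inequality holds for all $p>d-1$. Kim and Lee [8] then proved logarithmic Hessian estimates of order $p/(d-1)$. The number $d(d-1)$ appears in their application to Grushin operators.

For constant $K$, let $\mathcal H_d(K)$ be the best constant in $\sup_{B_1}u\le \mathcal H\inf_{B_1}u$ for positive $K$-solutions in $B_2$. Let $\alpha_d(K)$ be the supremum of the $\alpha\in(0,1]$ for which $K$-solutions satisfy
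$$\|u\|_{C^\alpha(B_1)}\le C(d,K,\alpha)\|u\|_{L^\infty(B_2)}.$$
Krylov and Safonov [9] proved that $\mathcal H_d(K)<\infty$ and $\alpha_d(K)>0$. Mooney [10] obtained $\alpha_d(K)\ge\exp(-CK^{d-1})$. In the other direction, Safonov [11] showed that $\alpha_d(K)\to0$ for $d\ge3$, and radial solutions give $\mathcal H_d(K)\ge e^{cK}$. I know of no earlier example with $\log\mathcal H_d(K)$ superlinear in $K$. For the corresponding questions in divergence form, see [2, 7].

### New results

**Theorem A.** Let $u>0$ be a $K$-solution in $B_2\subset\mathbb R^d$, $d\ge2$. Then
$$
\log\frac{\sup_{B_1}u}{\inf_{B_1}u}\le
\begin{cases}
C(d,p)\,\|K\|_{L^p(B_2)}^{\frac{(d-1)p}{p-d(d-1)}} &\text{if } d(d-1)<p<\infty,\\[4pt]
C(d)\,\|K\|_{\infty}^{d-1}\log(2\|K\|_\infty),\\[4pt]
C\,\|K\|_{L^1(B_2)} &\text{if } d=2.
\end{cases}
$$

**Theorem B.** Let $d\ge3$ and let $K$ be a sufficiently large number. There are a smooth diagonal matrix field $I\le a\le KI$ and a smooth positive solution of $a_{ij}\partial_{ij}u=0$ in $B_2$ such that, with $C=C(d)$,
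$$
|\{a\ne I\}|\le K^{-d(d-1)}(\log K)^C,
\qquad
\log\frac{\sup_{B_1}u}{\inf_{B_1}u}\ge \frac{K^{d-1}}{(\log K)^{C}}.
$$

**Theorem C.** Let $d\ge3$ and let $K$ be sufficiently large. There is $0<\gamma\le\exp(-K^{d-1}/(\log K)^C)$ with the following property. For every $\delta\in(0,1)$ there are a smooth diagonal field $I\le a\le KI$ and a smooth solution in $B_2$ with $|u|\le4$ and $\operatorname{osc}_{B_\delta}u\ge\delta^\gamma$.

**Corollary.**

1. For $d\ge3$, a Harnack inequality with constant controlled by $\|K\|_{L^p}$ holds if $p>d(d-1)$ and fails if $p<d(d-1)$. For every finite $p>d(d-1)$, the power of $\|K\|_{L^p}$ in Theorem A is optimal.
2. For $d=2$, such an inequality holds if and only if $p\ge1$.
3. For $d\ge3$ and large constant $K$, both $\log\mathcal H_d(K)$ and $\log(1/\alpha_d(K))$ lie between $K^{d-1}/(\log K)^C$ and $CK^{d-1}\log K$.

*Proof.* The largest eigenvalue of the field in Theorem B satisfies
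$$\int_{B_2}\|a\|^p\le|B_2|+K^{p-d(d-1)}(\log K)^C.$$
Together with Theorem A, this gives (1). Theorems A–C and Mooney's bound give (3).

For the failure in (2), take $u=5+x_1^2-x_2^2+M\sqrt{x_1^2+\eta^2}$ and $K=\partial_{11}u/2$. As $\eta\to0$, $K$ stays bounded in $L^1(B_2)$ and tends to $1$ almost everywhere. So $\int_{B_2} K^p\to|B_2|$ for $p<1$, while $u(e_1)/u(0)\to(6+M)/5$, and $M$ is arbitrary. ∎

The endpoint $p=d(d-1)$ for $d\ge3$ and the exact logarithmic factors remain open.

The main contribution is the construction behind Theorems B and C, in Sections 3–6. Theorem A builds on Mooney's contact-set argument, which was adapted to unbounded $K$ in [8].

Constants $c,C$ depend only on $d$, and in Section 2.2 also on $p$.

## 2. Proof of Theorem A

Inf-convolutions of a $K$-supersolution $u$ are semiconcave and increase to $u$ locally uniformly. On smaller domains they are $K_\eta$-supersolutions, with $K_\eta\to K$ locally uniformly. We use the standard paraboloid estimate (see [12, 10]).

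**Lemma 2.1.** Let $u$ be a semiconcave $K$-supersolution near a closed ball $\bar B$, let $M>0$, and let $X\Subset B$ be Borel. Suppose that for each $y$ in a set $Y$, the function $u+M|\cdot-y|^2$ attains its minimum over $\bar B$ at a point of $X$. Then $Y$ has outer measure at most $C\int_XK^{d-1}$.

*Proof.* At a contact point $x$, $u$ is differentiable and $y=x+\nabla u(x)/(2M)$. This map is Lipschitz on the contact points in $X$. At almost every such point $D^2u\ge-2MI$. The supersolution inequality then shows that the least eigenvalue of $D^2u$ is nonpositive and the others are at most $2dMK$. The Jacobian is therefore at most $(1+dK)^{d-1}$, and the area formula applies. ∎

### 2.1. A weak Harnack inequality

**Proposition 2.2.** Let $u\ge0$ be a $K$-supersolution in $B_{12}$, with $u(z_0)\le1$ for some $z_0\in\bar B_1$. Let $1\le q\le\infty$, and let $J\ge1$ be the $L^q$ norm of $K^{d-1}$ for normalized measure on $B_{12}$. Put $k_j=\sum_{i=0}^j\lceil C_0J2^{i/q}\rceil$, with $C_0(d)$ large. Then
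$$|\{u>2^{k_j+5}\}\cap B_2|\le 2^{-j-2}|B_1|\qquad(j\ge0).$$

The case $q=1$ is the endpoint $p=d-1$, which is not covered in [3].

*Proof.* By inf-convolution we may assume that $u$ is semiconcave. Let $A_k$ be the set of points that minimize $u+2^k|\cdot-y|^2$ over $\bar B_{11}$ for some vertex $y\in\bar B_4$. Comparison with $z_0$ gives $A_k\Subset B_{10}$ and $u\le2^{k+5}$ on $A_k$.

Taking convex combinations of the minimized functions shows that $\{k:x\in A_k\}$ is an interval of integers. Hence the sets $A_{k+1}\setminus A_k$ are disjoint. Adding $2^k|\cdot-x|^2$ shows that $A_k\cap B_4\subset A_{k+1}$.

Fix $k$, and let $P_y=c(y)-2^k|\cdot-y|^2$ touch $u$ from below. For $x\in B_4$, choose $y\in\bar B_4$ maximizing $P_y(x)$. Any two such maximizing pairs satisfy
$$(x-\tilde x)\cdot(y-\tilde y)\ge0.\tag{2.1}$$
Thus $x\mapsto (x+y)/2$ has a 2-Lipschitz inverse. Let $\hat x\in A_{k+1}$ have vertex $(x+y)/2$. If also $\hat x\in A_k$, with vertex $\tilde y$, then comparing gradients gives $\hat x+\tilde y=x+y$. Since $(\hat x,\tilde y)$ is a maximizing pair, (2.1) gives $\hat x=x$. So $x\notin A_k$ implies $\hat x\notin A_k$.

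The point $\hat x$ minimizes $u-P_y+2^k|\cdot-x|^2$. If $z\in A_k$ has vertex $\tilde y$, then
$$(u-P_y)(z)=(P_{\tilde y}-P_y)(z)\le 2^{k+4}|z-x|.$$
Therefore $|\hat x-x|^2\le30\operatorname{dist}(x,A_k)$. For $\rho\le4$, Lemma 2.1 now gives
$$|B_\rho\setminus A_k|\le C\int_{B_{\rho'}\cap A_{k+1}\setminus A_k}K^{d-1}.\tag{2.2}$$
This holds with $\rho'=10$, and with any $\rho'>\rho$ such that $\operatorname{dist}(\cdot,A_k)\le(\rho'-\rho)^2/30$ on $B_\rho$.

Let $\rho_j=2+2^{-j/(2d)}$, and fix a small $c_0(d)\le|B_1|/4$. We prove by induction that
$$|B_{\rho_j}\setminus A_{k_j}|\le c_02^{-j}.$$
For $j=0$, sum (2.2) over $k<k_0$ with $\rho'=10$.

Assume the bound for $j$. A ball of radius $(\rho_j-\rho_{j+1})^2/30$ centered in $B_{\rho_{j+1}}$ lies in $B_{\rho_j}$ and has volume greater than $c_02^{-j}$. So it meets every $A_k$ with $k\ge k_j$. Summing (2.2) over $k_j\le k<k_{j+1}$ gives
$$(k_{j+1}-k_j)\,|B_{\rho_{j+1}}\setminus A_{k_{j+1}}|\le C\int_{B_{\rho_j}\setminus A_{k_j}}K^{d-1}\le CJ2^{-j(1-1/q)}.$$
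This closes the induction if $C_0$ is large. ∎

### 2.2. The case $p>d(d-1)$

By scaling and chaining balls, we may assume that $u$ is a solution in $B_{12}$ with $\inf_{B_1}u=1$. Take $q=p/(d-1)>d$. Let $v$ be a sup-convolution of $u$ such that, near $\bar B_2$, $u\le v\le2u$ and $-v$ is a $2K$-supersolution.

Let $\varrho_k$ be the least $r\in[1,2]$ with $\max_{\bar B_r}v\ge2^k$, or $2$ if there is none. Put $\delta_k=\varrho_{k+1}-\varrho_k$. If $\delta_k>0$, there is $z\in\bar B_{\varrho_k}$ with $v(z)\ge2^k$, and $v\le2^{k+1}$ on $\bar B_{\delta_k}(z)$. For $|y-z|\le\delta_k/4$, the function $v-2^{k+2}\delta_k^{-2}|\cdot-y|^2$ is at least $\frac34 2^k$ at $z$ and negative on $\partial B_{\delta_k}(z)$. By Lemma 2.1,
$$\delta_k^d\le C\int_{B_2\cap\{2^{k-1}<v\le2^{k+1}\}}K^{d-1}.$$

Put $n_j=k_j+7$. Hölder's inequality and Proposition 2.2 give
$$\sum_{n_j\le k<n_{j+1}}\delta_k\le C\big(J2^{j/q}\big)^{1-1/d}\big(J2^{-j(1-1/q)}\big)^{1/d}=CJ2^{-j(1/d-1/q)}.$$
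Hence $\sum_{k\ge n_j}\delta_k<1$ for some $j$ with $2^{j(1/d-1/q)}\le CJ$. Since $\varrho_k=2$ for large $k$, we get $\varrho_{n_j}>1$, that is, $\sup_{B_1}v<2^{n_j}$. Finally, $n_j\le CJ^{q/(q-d)}$ if $q<\infty$, and $n_j\le CJ\log(2J)$ if $q=\infty$. These are the first two bounds.

### 2.3. The plane

As in Serrin's classical argument [13], we use a curve on which $u$ is large. Take $q=1$. By scaling and chaining, it suffices to show $u(0)\le e^{CJ}$ when $u$ is a positive solution in $B_{240}$ with $\inf_{B_1}u=1$. Here $J=\int_{B_{240}}K$.

Put $T=u(0)/2$. By the maximum principle, a simple polygonal arc in $\{u>T\}$ joins $0$ to the boundary of $[-25,25]^2$. After a rotation, it first reaches this boundary on the top side. A subarc then separates the strip $\{0<x_2<25\}$ into a left and a right part. By continuity, some disc $B_1((t,12.5))$ with $|t|\le26$ has half its area in each part.

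For either part, the function equal to $\min(u,T)$ there and to $T$ elsewhere is a $K$-supersolution in the strip. Proposition 2.2 with $j=0$, applied to multiples of these two functions, gives $u\ge Te^{-CJ}$ on the whole disc. Applying it to $u(20\,\cdot)$ with a fixed large $j$ gives $Te^{-CJ}\le e^{CJ}$. This completes the proof of Theorem A. ∎

## 3. Two multiscale barriers

From now on $d\ge3$. The idea is to start with an upper and a lower barrier that are in the wrong order. We add oscillations at finer and finer scales until they are ordered everywhere, while barely changing each at one chosen point. Three operations are used.

- A barrier can be raised by a large factor off a periodic network of tubes. This uses up ellipticity (Lemma 4.3).
- The ellipticity can be recovered outside an exceptional set of density about $K^{1-d}$ (Lemma 4.4, in the spirit of staircase laminates [5]). On that set the two barriers use *disjoint* networks, so at each point one of them can still grow.
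- A barrier with almost no ellipticity to spare must regain a margin on the next exceptional set. It does so by "betting" on this rare event, at relative cost about $K^{1-d}$ (Lemma 4.5).

The process can therefore be repeated about $K^{d-1}$ times. We implement it by following a single touching point through the scales.

### 3.1. Parameters

Let $L$ be an integer, large in terms of $d$. Put
$$\theta=2^{-L},\quad \tau=L^{-3},\quad s=L^4,\quad \varepsilon=\theta^{2d},\quad R=L^3\theta^{-10d},\quad N=L(1+dL)+1,$$
$$\kappa_0=L^{15},\quad \kappa_1=\kappa_0^3/\theta,\quad \kappa_2=\kappa_0\kappa_1,\quad \Pi=(L^3\theta)^{1-d},\quad n=\lfloor\Pi/(16\kappa_0)\rfloor .$$
Given a large $K$, take the largest $L$ with $1+3\kappa_2\le K$. Then
$$\Pi\ge n\ge K^{d-1}/(\log K)^C,\qquad (2R^4)^N\le e^{s/20}.\tag{3.1}$$
The scales are $r_t=R^{-2t}$ and $\ell_t=Rr_t=r_{t-1}/R$.

The integers $t>N$ are called *steps*. For $k\ge1$, *block $k$* consists of the steps $kN<t\le(k+1)N$. A block is made of $L$ *rounds* followed by one *final* step. A round is one *wide* step followed by $dL$ *thin* steps.

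### 3.2. Sets

Write $\|y\|=\operatorname{dist}(y,\mathbb Z)$. Let $\vartheta_t=\tau$ for wide $t$ and $\vartheta_t=\theta$ for thin $t$, and set
$$S_t=\{z:\|z_j/\ell_t\|\le\vartheta_t\text{ for some }j\}.$$
The exceptional set $Z_k$ consists of the points that lie in $S_t$ for all $L$ wide steps of block $k$, or for at least $d-1$ of its thin steps.

Define $\tilde S_t$ and $\tilde Z_1$ in the same way, with $2\vartheta_t$ in place of $\vartheta_t$. Up to null sets, membership in $\tilde S_t$ depends only on the first base-$R^2$ digits of the fractional parts of the $z_j/\ell_t$. These events are therefore independent, with probabilities at most $4d\vartheta_t$. So the $\ell_{N+1}$-periodic set $\tilde Z_1$ has density at most
$$(4d\tau)^L+(4dN\theta)^{d-1}\le1/\Pi.\tag{3.2}$$

Let $\sigma\in\{+,-\}$ and let $t$ be wide or final. Put $y_t^\sigma(z)=z/\ell_t$, except that $y_t^+(z)=z/\ell_t-\frac12\mathbf 1$ for final $t$, where $\mathbf 1=(1,\dots,1)$. The network is
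$$T_t^\sigma=\{z:\text{at least }d-1\text{ coordinates of }y_t^\sigma(z)\text{ are within }\tau\text{ of }\mathbb Z\}.$$
For wide $t$ we have $T_t^\sigma\subset S_t$. For final $t$ we have $T_t^+\cap T_t^-=\emptyset$, because $2(d-1)>d$.

The region where barrier $\sigma$ can grow in block $k$ is defined by
$$O_1^\sigma=\mathbb R^d,\qquad O_{k+1}^\sigma=(O_k^\sigma\setminus Z_k)\cup\big(Z_k\setminus T^\sigma_{(k+1)N}\big).$$
By induction, $O_k^+\cup O_k^-=\mathbb R^d$.

For $t$ in block $k$, put $U_t^\sigma=\emptyset$ if $t$ is thin and $U_t^\sigma=Z_k$ if $t$ is final. If $t$ is wide, let $U_t^\sigma$ be the set of points of $O_k^\sigma$ that lie in $S_{t'}$ for at most $d-2$ thin steps $t'<t$ of block $k$.

**Lemma 3.1.** For every $z$ and $k$ there are a sign $\sigma$ and a wide or final step $t$ of block $k$ with $z\in U_t^\sigma\setminus T_t^\sigma$. If $k=1$ and $z\notin Z_1$, both signs work.

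*Proof.* If $z\in Z_k$, use the final step. Otherwise choose $\sigma$ with $z\in O_k^\sigma$, and a wide step with $z\notin S_t$. ∎

### 3.3. Profiles

For $0<\vartheta\le\frac14$, let $\zeta_\vartheta:\mathbb R\to[0,1]$ be smooth and 1-periodic, equal to $1$ for $\|y\|\le\vartheta/2$ and to $0$ for $\|y\|\ge\vartheta$. Let $\xi_\vartheta$ be the periodic function with minimum $0$ and $\xi_\vartheta''=\zeta_\vartheta/\int_0^1\zeta_\vartheta-1$. We may assume that the $k$-th derivatives of both functions are at most $C\vartheta^{-k}$ for $k\le3$. Also $0\le\xi_\vartheta\le1$, $-1\le\xi_\vartheta''\le1/\vartheta$, and
$$\xi_\vartheta''=-1\ \text{ for }\|y\|\ge\vartheta,\qquad \xi_\vartheta''\ge\frac1{4\vartheta}\ \text{ for }\|y\|\le\vartheta/2.$$

Put $\phi=\exp(-s\zeta_{\tau/2})$ and $\xi=\xi_{\tau/4}$. For $y\in\mathbb R^d$ let
$$\Sigma_i(y)=\sum_{j\ne i}\phi(y_j),\qquad \Psi(y)=\min_{1\le i\le d}\Big(1+\frac{\xi(y_i)}d\Big)\Sigma_i(y).$$
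Then $\Psi\circ y_t^\sigma\ge1$ off $T_t^\sigma$, and $\Psi(y)\le2de^{-s}$ if $\|y_j\|\le\tau/4$ for all $j$.

### 3.4. The function $\Theta$

The *data* are a sign $\sigma$, a locally bounded weight $W\ge0$, and sets $E_k\subset\mathbb R^d$ that are empty for large $k$. We drop $\sigma$ from the notation when it is fixed.

A point *gains* at a wide or final step $t$ of block $k$ if it lies in $(E_k\cap U_t)\setminus T_t$. Define $h_N=W$ and
$$h_t(z)=\begin{cases}e^{s/2}h_{t-1}(z)&\text{if $z$ gains at step }t,\\ h_{t-1}(z)/2&\text{otherwise,}\end{cases}\qquad H_t=h_{t-1}1_{E_k\cap U_t}.$$

We smooth $H_t$ as follows. With $r=r_{t-1}$, let $\tilde H(x)=\sup_{B_{r/4}(x)}H_t$, and let $g$ be the standard mollification of $\tilde H^{1/s}$ at radius $r/4$. Put $\alpha_t=(eg)^s$. Then
$$e^sH_t(x)\le\alpha_t(x)\le e^s\sup_{B_{r/2}(x)}H_t.\tag{3.3}$$
If $H_t\le m$ on $B_{r/2}(x)$, then $|D^kg(x)|\le Cr^{-k}m^{1/s}$. The chain rule then gives
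$$|D^k\alpha_t(x)|\le C(s/r)^k\big(\alpha_t(x)+m\big),\qquad k\le3.\tag{3.4}$$

Finally put
$$\Theta_t=\ell_t^2\,\alpha_t\,\Psi\circ y_t,\qquad\Theta=\sum_t\Theta_t,$$
with $\Theta_t=0$ for thin $t$. The sum is finite, continuous and nonnegative.

**Lemma 3.2.** Let $t_0\ge N$.

(a) If $z$ gains at $j\ge1$ of the steps $t_0<t\le t_0+bN$, then
$$\Theta(z)\ge e^{s(j/2-b/20)}\,r_{t_0}^2h_{t_0}(z).$$

(b) Suppose that $\Theta_t(z)=0$ for $t\le t_0$, and that for each wide or final $t>t_0$ all coordinates of $y_t(z)$ are within $\tau/4$ of $\mathbb Z$. Then
$$\Theta(z)\le R^{-1}r_{t_0}^2\sup_{B_{r_{t_0}}(z)}h_{t_0}.$$

*Proof.* (a) At the last of these gains, $\Theta_t(z)\ge r_t^2h_t(z)$. Now use (3.1).

(b) The ball $B_{r_{t-1}}(z)$ lies in $T_{t'}$ for all wide or final $t'$ with $t_0<t'<t$. So $h_{t-1}\le h_{t_0}$ on it. By (3.3), $\Theta_t(z)\le2d\ell_t^2\sup h_{t_0}$. Sum over $t>t_0$. ∎

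## 4. Following a touching point

For a quadratic polynomial $Q$, write $Q_{jj}=\partial_{jj}Q$ and
$$m(Q)=-\min_jQ_{jj},\qquad\kappa(Q)=\Delta Q/m(Q).$$
We only consider $Q$ with $m(Q)>0$. Note that $Q_{jj}\le(\kappa(Q)+d)m(Q)$ and $m(Q)\ge-\Delta Q/d$. We say that $Q$ *touches* $v$ at $x$ on a set if $Q\ge v$ on that set, with equality at $x$.

**Proposition 4.1.** Let $t_0=k_0N$ with $k_0\ge1$, and let $\mathcal B=\bar B_{r_{t_0}}(x_0)$. Assume that
$$\Theta_t=0\text{ on }\mathcal B\text{ unless }t_0<t\le t_0+2nN,\qquad \kappa(Q)\le\kappa_0,\qquad m(Q)\ge\sup_{\mathcal B}h_{t_0}.\tag{4.1}$$
Let $v:\mathcal B\to[-\infty,\infty)$ be upper semicontinuous, and suppose that $Q$ touches $v-\Theta$ at $x_0$ on $\mathcal B$. Then a quadratic $\bar Q$ touches $v$ at some $\bar x\in\mathcal B$, on a neighborhood of $\bar x$, and
$$\kappa(\bar Q)\le2\kappa_2,\qquad m(\bar Q)\ge2^{-2nN}m(Q),\qquad v(\bar x)\ge\min_{\mathcal B}Q+\tfrac12\Theta(\bar x).$$

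Subtracting a constant from $Q$ and $v$, we assume $\min_{\mathcal B}Q=0$. Put $v_t=v-\sum_{t'>t}\Theta_{t'}$.

A *position at time $t$* is a pair $(x_t,Q_t)$ such that, on $\mathcal B_t=\bar B_{r_t}(x_t)$, the quadratic $Q_t$ is nonnegative and touches $v_t$ at $x_t$. A *move* at step $t$ takes a position at time $t-1$ to a position at time $t$ such that
$$\mathcal B_t\subset\mathcal B_{t-1},\qquad Q_t\ge(1-\varepsilon)Q_{t-1}+\Theta_t\ \text{ on }\mathcal B_t,\qquad m(Q_t)\ge\tfrac12m(Q_{t-1}).\tag{4.2}$$

In the next four lemmas, $x,Q,m,\mathcal B,r$ refer to time $t-1$, and primed letters to time $t$. We write $\ell=\ell_t$ and $\hat{\mathcal B}=\bar B_{r/2}(x)$. If $\Theta_t=0$ on $\hat{\mathcal B}$, then keeping $x$ and $Q$ is a move, which we call *passing*.

**Lemma 4.2 (zooming in).** Let $\Phi_i$ be finitely many smooth functions with
$$0\le\ell^2\min_i\Phi_i-\Theta_t\le\theta^{-3}\ell^2m\quad\text{on }\hat{\mathcal B}.$$
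Then there are a point $x'$ with $\mathcal B'\subset\hat{\mathcal B}$, an index $i$ minimizing $\Phi_i(x')$, and a quadratic $Q'$ touching $v_t$ at $x'$ on $\mathcal B'$, such that $Q'\ge(1-\varepsilon)Q+\Theta_t$ on $\mathcal B'$ and, for all $j$,
$$Q'_{jj}\le Q_{jj}+\ell^2\partial_{jj}\Phi_i(x')+2\varepsilon m+CR^{-1}\ell^3\sup_{\mathcal B'}|D^3\Phi_i|.\tag{4.3}$$

*Proof.* Put $\delta=\theta^{-3}\ell^2m\le\varepsilon mr^2/16$. The function
$$v_t-Q-\ell^2\min_i\Phi_i-\varepsilon m|\cdot-x|^2$$
is at most $-\varepsilon m|\cdot-x|^2$ on $\hat{\mathcal B}$, and is at least $-\delta$ at $x$. So it attains its maximum $\mu\ge-\delta$ at some $x'$ with $|x'-x|\le r/4$.

If $i$ is minimizing at $x'$, then $P=Q+\ell^2\Phi_i+\varepsilon m|\cdot-x|^2+\mu$ touches $v_t$ there. Let $Q'$ be the second-order Taylor polynomial of $P$ at $x'$, plus $Cr_t\sup_{\mathcal B'}|D^3P|\,|\cdot-x'|^2$. Then (4.3) holds, and $Q'\ge P\ge Q+\Theta_t-\delta$ on $\mathcal B'$.

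Finally, $Q\ge0$ on $\mathcal B$ and $Q_{jj}=-m$ for some $j$. A second difference of step $r/2$ gives $Q\ge mr^2/8$ on $\hat{\mathcal B}$. Thus $\delta\le\varepsilon Q$ there. ∎

**Lemma 4.3 (network move).** Let $t$ be wide or final. Suppose that $\kappa(Q)\le\kappa$ with $1\le\kappa\le\kappa_1$, and that $m\ge\sup_{\mathcal B}h_{t-1}$. There is a move with $\kappa(Q')\le\kappa_0\kappa$ such that, if $\mathcal B'\not\subset T_t$, then
$$\kappa(Q')\le\kappa_0,\qquad m'\ge e^{s/2}\sup_{\mathcal B'}H_t.$$

*Proof.* Relabel the coordinates so that $Q_{11}=-m$. Put $M=(\kappa+d)m\le\theta^{-2}m$, so that $Q_{jj}\le M$ for all $j$. Put $A=\alpha_t+15d^2M$. By (3.3) and (3.4), on $\hat{\mathcal B}$,
$$Ae^{-s}\le M,\qquad\ell^k|D^kA|\le C(s/R)^kA\quad(k\le3).$$
With $y=y_t(\cdot)$, define
$$\Phi_0=2A\Sigma_1(y),\qquad \Phi_i=\Big(1+\frac{\xi(y_i)}d\Big)A\Sigma_i(y)+\big(2\xi(y_i)+5d^2\big)M\quad(1\le i\le d).$$
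Then $0\le\min_i\Phi_i-\alpha_t\Psi(y)\le CM$, so Lemma 4.2 applies.

Since $s/\tau=L^7$, we have $\ell^k|D^k\Phi_i|\le CL^{7k}\Phi_i$ for $k\le3$. In particular, $A$ and $\Phi_i$ vary by at most a factor $2$ on $\mathcal B'$. Let $\partial^2_{y_j}$ denote differentiation with $A$ held fixed. Evaluating everything at $x'$, (4.3) gives
$$Q'_{jj}\le Q_{jj}+\partial^2_{y_j}\Phi_i+2\varepsilon(m+\Phi_i),\qquad\Delta Q'\le CL^{14}(M+\Phi_i).\tag{4.4}$$

*Case $i=0$.* From $\Phi_0\le\Phi_1$ we get $A\Sigma_1\le8d^2M$, and in particular $\Sigma_1<1$. As $\partial^2_{y_1}\Phi_0=0$, (4.4) gives $Q'_{11}\le-m/2$ and $\kappa(Q')\le CL^{14}\kappa\le\kappa_0\kappa$.

*Case $i\ge1$.* Put $X=A\Sigma_i$. We claim that $\|y_i\|>\tau/4$. Otherwise $A\phi(y_i)\le M$, and
$$X+5d^2M\le\Phi_i\le\Phi_0\le2(X+M)$$
gives $X>4d^2M$. Choose $k\ne i$ with $\phi(y_k)$ largest. Then $A\Sigma_k\le(1-1/d)X+M$, so
$$\Phi_k\le(1-d^{-2})X+(4+5d^2)M<X+5d^2M\le\Phi_i.$$
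This contradicts the minimality of $\Phi_i$ and proves the claim.

Hence $\xi''(y_i)=-1$ and $\partial^2_{y_i}\Phi_i=-X/d-2M$. Since $\Phi_i\le C(M+X)$, (4.4) gives
$$m'\ge\tfrac12(M+X/d),\qquad\kappa(Q')\le CL^{14}\le\kappa_0.$$

If $\mathcal B'\not\subset T_t$, then two coordinates of $y(x')$ satisfy $\|y_j\|\ge\tau/2$, so every $\Sigma_k$ is at least $1$. We are then in the second case, and by (3.3),
$$m'\ge\frac{A(x')}{2d}\ge\frac{e^s}{4d}\sup_{\mathcal B'}H_t\ge e^{s/2}\sup_{\mathcal B'}H_t.\qquad∎$$

**Lemma 4.4 (recovery).** Suppose that the position just after a wide step has $\kappa\le\kappa_0^2$. There are moves for the following $dL$ thin steps, after which one of the following holds:

1. $\kappa\le1$;
2. $\kappa\le\kappa_1$, and the current ball lies in $S_t$ for $d-1$ of these steps.

*Proof.* Initially all indices $1,\dots,d$ are *live*. We maintain $Q_{jj}\le3\kappa_0^2m$ for live $j$. As soon as $\kappa\le1$, or $d-1$ indices have died, we pass for the rest of the round.

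Until then, choose $i$ with $Q_{ii}=-m$ and a live $j\ne i$. Apply Lemma 4.2 to the single function
$$\Phi(z)=4\kappa_0^2m\,\xi_{\theta/2}(z_j/\ell).$$
The error terms in (4.3) total at most $3\varepsilon m$. There are two outcomes.

- *Success:* $\|x'_j/\ell\|\ge\theta/2$. Then $Q'_{jj}\le-4m$, so $m'\ge4m$. Also $\Delta Q'\le\Delta Q$.
- *Death of $j$:* $\|x'_j/\ell\|<\theta/2$. Then $\mathcal B'\subset S_t$, $m'\ge(1-3\varepsilon)m$, and $\Delta Q'\le\Delta Q+9\kappa_0^2m/\theta$.

The ratios $Q_{jj}/m$ for live $j$ are initially at most $2\kappa_0^2$. A success preserves this upper bound, and each of the at most $d-1$ deaths multiplies it by at most $1+7\varepsilon$. So the maintained inequality holds. In the same way, $\kappa\le C\kappa_0^2/\theta\le\kappa_1$ throughout.

Any $dL$ steps with at most $d-2$ deaths contain $L$ consecutive successes. After these, $\kappa\le4^{-L}\kappa_1\le1$. So one of the two stopping conditions is reached. ∎

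**Lemma 4.5 (betting).** Let $t$ be wide or thin, with $\Theta_t=0$ on $\hat{\mathcal B}$. Suppose that $\kappa(Q)\le1/w$ with $\theta^2\le w\le1$, and let $\theta^dw\le b\le w/2$. There is a move with $\kappa(Q')\le1/w'$, where
$$w'=\begin{cases}w-b+cb/\vartheta_t&\text{if $\mathcal B'$ meets }S_t,\\ w-b&\text{otherwise.}\end{cases}$$

*Proof.* Put $\eta=b/(8dw)\in[\varepsilon,1/(16d)]$. Choose $i$ with $Q_{ii}=-m$. Let $\beta_i=\eta m$, and let $\beta_j=\eta m/w$ for $j\ne i$. Apply Lemma 4.2 to
$$\Phi(z)=\sum_j\beta_j\big(1-\xi_{4\vartheta_t}(z_j/\ell)\big).$$
Again the error terms total at most $3\varepsilon m$. Hence
$$m'\ge(1-4\eta)m,\qquad\Delta Q'\le(1+4d\eta)m/w.$$
Since $(1-4\eta)/(1+4d\eta)\ge1-b/w$, we get $\kappa(Q')\le1/(w-b)$.

If $\mathcal B'$ meets $S_t$, then $\|x'_j/\ell\|\le2\vartheta_t$ for some $j$. Put $X=\eta/(16\vartheta_t)$. If $j=i$, then $m'\ge(1-4\eta+X)m$. If $j\ne i$, then $\Delta Q'\le(1+4d\eta-X)m/w$. In either case the bound on $\kappa(Q')$ improves by the factor $1+X/2$. Finally,
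$$(w-b)(1+X/2)\ge w-b+\frac{b}{512\,d\,\vartheta_t}.\qquad∎$$

### Proof of Proposition 4.1

Put $w_j=(1-j/(4n))/\kappa_2$ for $0\le j\le2n$. We make moves so that the following hold.

- **(I)** At the start of block $k=k_0+j$, $\kappa\le1/w_j$.
- **(II)** If the ball at the start of block $k$ meets $O_k$, then $\kappa\le\kappa_0$.
- **(III)** At every time $t$, $m(Q_t)\ge\sup_{\mathcal B_t}h_t$.

They hold initially by (4.1). A network move preserves (III). We use the other moves only when $\mathcal B_{t-1}$ misses $U_t$. In that case $\Theta_t=0$ on $\hat{\mathcal B}$ by (3.3), no point of the ball gains, and (III) follows from (4.2).

We first handle the $L$ rounds of block $k=k_0+j$.

*Case A: the ball at the start of the block meets $O_k$.* In each round make a network move, which gives $\kappa\le\kappa_0^2$, and then apply Lemma 4.4. If its second alternative occurs, the ball lies in $Z_k$ and misses $U_t$ for all later wide steps of the block. We then pass until the final step. So, just before the final step, either $\kappa\le1$, or the ball lies in $Z_k$ and $\kappa\le\kappa_1$.

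*Case B: that ball misses $O_k$.* We maintain $\kappa\le1/(w_{j+1}+\pi)$, where the "pot" $\pi$ is initially $1/(4n\kappa_2)$. While $\pi<1/\kappa_1$, apply Lemma 4.5 with $w=w_{j+1}+\pi$ and $b=\pi/N$, and replace $\pi$ by $w'-w_{j+1}$. Once $\pi\ge1/\kappa_1$, pass until the final step.

Since $(1-1/N)^N\ge\frac14$, the pot never falls below a quarter of its initial value. Hence $b/w\ge1/(17nN)\ge\theta^d$, and the lemma applies. Whenever the new ball meets $S_t$, the pot is multiplied by at least $c/(N\vartheta_t)$. This factor is at least $2^d$ at a wide step and at least $1/(L^3\theta)$ at a thin step.

Suppose that the ball just before the final step meets $Z_k$. The balls are nested, so they met $S_t$ at all $L$ wide steps or at $d-1$ thin steps. Since $2^{dL}\ge\Pi$, either we stopped betting early or
$$\pi\ge\frac{\Pi}{16n\kappa_2}\ge\frac1{\kappa_1}.$$
In both events $\kappa\le\kappa_1$.

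*The final step.* If the ball misses $Z_k$, we pass, and (I) holds for the next block in both cases. If it meets $Z_k$, then $\kappa\le\kappa_1$ in both cases. A network move then gives $\kappa\le\kappa_2$, so (I) holds again.

To check (II), suppose that the new ball contains $z\in O_{k+1}$. If $z\in Z_k\setminus T_{(k+1)N}$, we made a network move, and Lemma 4.3 gives $\kappa\le\kappa_0$. If $z\in O_k\setminus Z_k$, we were in Case A and had $\kappa\le1$ before the final step. So $\kappa\le\kappa_0$ after it.

Let $(\bar x,\bar Q)$ be the position after $2n$ blocks. On its ball $v_t=v$, and (I) gives $\kappa(\bar Q)\le2\kappa_2$. Iterating (4.2) gives the bound on $m(\bar Q)$, as well as
$$v(\bar x)=\bar Q(\bar x)\ge(1-\varepsilon)^{2nN}\Theta(\bar x)\ge\tfrac12\Theta(\bar x).\qquad∎$$

## 5. Choosing smooth coefficients

We now choose an equation that is nearly minimizing where $u$ lies above a given function $\psi$, and nearly maximizing where $u$ lies below it.

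**Lemma 5.1.** Let $\psi,\chi\in C^\infty(\mathbb R^d)$ with $0\le\chi\le1$, and let $\nu>0$. There are a smooth diagonal field $I\le a\le(1+3\kappa_2\chi)I$ on $B_2$ and a solution $u\in C^\infty(B_2)\cap C(\bar B_2)$ of $a_{ij}\partial_{ij}u=0$, with $u=\psi$ on $\partial B_2$, such that for both signs $\sigma$,
$$\Delta(\sigma u)+3\kappa_2\min_j\partial_{jj}(\sigma u)\ge-\nu\quad\text{wherever }\chi=1\text{ and }\sigma(u-\psi)\ge\nu.\tag{5.1}$$

*Proof.* For small $\eta>0$ put
$$G(X)=-\eta\log\Big(\frac1d\sum_je^{-X_{jj}/\eta}\Big).$$
This function of a symmetric matrix is smooth and concave, and $G(0)=0$. Its derivative is a nonnegative diagonal matrix of trace $1$. Also $0\le G(X)-\min_jX_{jj}\le\eta\log d$. Take $\eta$ with $3\kappa_2\eta\log d\le\nu$.

Let $\beta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\nu/2]$ and to $1$ on $[\nu,\infty)$. For Hölder continuous $w$, consider
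$$\Delta u+3\kappa_2\chi\sum_{\sigma=\pm}\sigma\,\beta\big(\sigma(w-\psi)\big)\,G(\sigma D^2u)=0\ \text{ in }B_2,\qquad u=\psi\ \text{ on }\partial B_2.\tag{5.2}$$
The operator is continuous, vanishes at $D^2u=0$, and is uniformly elliptic with constants independent of $w$. Near each point it is either concave or convex in $D^2u$, because the two cutoffs have disjoint supports. We use three standard facts.

- The Dirichlet problem in a ball for a continuous uniformly elliptic operator has a continuous viscosity solution [6, Theorem 1.1].
- Viscosity solutions of concave or convex uniformly elliptic equations with Hölder coefficients are locally $C^{2,\alpha}$ [4, Theorems 6.6 and 8.1]. So the solution of (5.2) is classical, and therefore unique.
- The global Hölder estimate for the Pucci class [4, Proposition 4.13] gives $\|u\|_{C^{\alpha_0}(\bar B_2)}\le M_0$, with $\alpha_0$ and $M_0$ independent of $w$.

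The set $\{\|w\|_{C^{\alpha_0}}\le M_0\}$ is compact and convex in $C(\bar B_2)$. The map $w\mapsto u$ preserves it, and is continuous by stability and uniqueness. Schauder's fixed point theorem gives a solution with $w=u$. Schauder estimates then show that $u$ is smooth in $B_2$.

Writing $G(X)=\big(\int_0^1DG(tX)\,dt\big):X$ turns (5.2) into a linear equation with the stated coefficients. Inequality (5.1) follows from the choice of $\eta$. ∎

**Lemma 5.2.** Let $u$ be as in Lemma 5.1 and let $f$ be smooth. Suppose that $\sigma u-f-\Theta^\sigma$ attains a nonnegative maximum over $\bar B_2$ at $x_0$. Suppose that a quadratic $Q$ touches $f$ at $x_0$ on $\mathcal B=\bar B_{r_{k_0N}}(x_0)$, that (4.1) holds, and that $\nu<2^{-2nN}m(Q)$. Then there is $\bar x\in\mathcal B\cap\bar B_2$ with
$$\sigma u(\bar x)\ge f(\bar x)-\operatorname{osc}_{\mathcal B}Q+\tfrac12\Theta^\sigma(\bar x),$$
at which either $\chi\ne1$ or $\sigma(u-\psi)<\nu$.

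*Proof.* Let $\mu\ge0$ be the maximum. Apply Proposition 4.1 to $v=\sigma u-\mu$, extended by $-\infty$ outside $\bar B_2$. This gives $\bar x$ and the inequality. If $\chi=1$ and $\sigma(u-\psi)\ge\nu$ at $\bar x$, then $\bar x\in B_2$, and (5.1) gives the contradiction
$$-\nu\le\Delta\bar Q-3\kappa_2m(\bar Q)\le-\kappa_2m(\bar Q)<-\nu.\qquad∎$$

## 6. The examples

### Proof of Theorem B

*The initial barriers.* Write $x=(x_1,x^\perp)$. Let $\omega(y)=e^{-|y|^2}-e^{-d}$ on $\mathbb R^{d-1}$, and put
$$V(x)=e^{n(2+x_1)/8},\qquad \lambda=C_1/n,\qquad f^-=-V\,\omega(x^\perp/\lambda),\qquad f^+=10-|x|^2.$$
On $\bar B_2$ we have $1\le V\le e^{n/2}$. Since $\Delta\omega>0$ on $\{\omega=0\}$, a large $C_1(d)$ gives
$$\Delta f^-\le-cn^2V\quad\text{where }f^-\le0.\tag{6.1}$$
Also $|D^kf^-|\le Cn^kV$ for $k\le3$.

*The data.* Let $E=Z_1\cap\{|x^\perp|\le d\lambda\}$.

- For $\sigma=-$, take $W^-=V$ and $E_k=\mathbb R^d$ for $1\le k\le n+1$.
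- For $\sigma=+$, take $W^+=1$ and $E_k=E$ for $2\le k\le n+1$.

All other $E_k$ are empty. Put
$$g^-=f^--\theta V+\tfrac12\Theta^-,\qquad g^+=f^+-1+\tfrac12\Theta^+.$$
On $\bar B_2$ we have $g^+\ge5$ and $g^-\ge-2V+\frac12\Theta^-$.

We claim that $g^->0$ off $E$. If $|x^\perp|>d\lambda$, then $f^->\theta V$. If $x\notin Z_1$, then Lemmas 3.1 and 3.2(a) and (3.1) give $\Theta^-\ge e^{2s/5}V$.

At a point of $E$, Lemma 3.1 shows that for one sign $\sigma$ there are at least $n/2$ gains. By Lemma 3.2(a), $\Theta^\sigma\ge e^nW^\sigma$ there. Therefore $g^++g^->0$ on all of $\bar B_2$.

*The equation.* Choose a smooth $\psi$ and $0<\nu<2^{-2nN}$ with
$$\max(0,-g^-)+\nu\le\psi\le g^+-\nu\quad\text{on }\bar B_2.$$
Let $\chi$ equal $1$ within distance $2r_{2N}$ of $E$ and vanish beyond distance $3r_{2N}$. Take $a$ and $u$ from Lemma 5.1. Then $I\le a\le KI$, and $u>0$ by the maximum principle. The set $\{a\ne I\}$ lies in $\tilde Z_1\cap\{|x^\perp|\le2d\lambda\}$. By (3.1) and (3.2),
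$$|\{a\ne I\}|\le Cn^{1-d}/\Pi\le K^{-d(d-1)}(\log K)^C.$$

*Comparison.* We claim that $\sigma u<f^\sigma+\Theta^\sigma$ on $\bar B_2$ for both signs. Otherwise the difference has a nonnegative maximum at some $x_0$.

Suppose that $\sigma=-$. Since $u>0$, we have $f^-(x_0)<0$. Take $k_0=1$, and let $Q$ be the second-order Taylor polynomial of $f^-$ at $x_0$ plus $Cn^3r_NV(x_0)|\cdot-x_0|^2$. It touches $f^-$ on $\mathcal B$. By (6.1),
$$\Delta Q<0,\qquad m(Q)\ge cn^2V(x_0)\ge\sup_{\mathcal B}V,\qquad\operatorname{osc}_{\mathcal B}Q\le\theta\inf_{\mathcal B}V.$$
Lemma 5.2 gives $\bar x$ with $-u(\bar x)\ge g^-(\bar x)$. Then $g^-(\bar x)<0$, so $\bar x\in E$ and $\chi(\bar x)=1$. Also $u(\bar x)\le\psi(\bar x)-\nu$. This contradicts the lemma.

Suppose that $\sigma=+$. If $\operatorname{dist}(x_0,E)\le r_{2N}$, apply Lemma 5.2 with $k_0=2$ and $Q=f^+$. We get $\chi(\bar x)=1$ and $u(\bar x)\ge g^+(\bar x)\ge\psi(\bar x)+\nu$, a contradiction. If $\operatorname{dist}(x_0,E)>r_{2N}$, then $\Theta^+$ vanishes near $x_0$ by (3.3). So $u(x_0)\ge f^+(x_0)>\psi(x_0)$, and $x_0$ is an interior maximum of $u-f^+$. Then $D^2u(x_0)\le-2I$, which contradicts the equation.

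*Conclusion.* Lemma 3.2(b) with $t_0=N$ gives $\Theta^-(0)\le V(0)/4$. Also $\Theta^+(e_2/2)=0$. Hence
$$u(0)\ge\tfrac12e^{n/4},\qquad 0<u(e_2/2)\le10.$$
By (3.1), this proves Theorem B. ∎

### Proof of Theorem C

Put $\gamma=e^{-n}$, $\langle x\rangle=(|x|^2+\delta^2)^{1/2}$ and $f=-\langle x\rangle^\gamma$. Since $d\ge3$,
$$\Delta f\le-\gamma\langle x\rangle^{\gamma-2},\qquad|D^jf|\le C\gamma\langle x\rangle^{\gamma-j}\quad(1\le j\le3).\tag{6.2}$$

*The data.* Let $\rho=r_N$, so that $r_{kN}=\rho^k$. For $x\in B_3$ define the integer $k(x)\ge3$ by
$$\rho^{k(x)-3}\le\langle x\rangle<\rho^{k(x)-4}.$$
For both signs take
$$E_k=\{x\in B_3:k(x)\le k<k(x)+n\},\qquad W=\gamma\langle x\rangle^{\gamma-2}\,2^{(k(x)-5)N}1_{B_3}.$$
Only finitely many $E_k$ are nonempty, since $\delta>0$. A point $x$ does not gain before block $k(x)$, so
$$h_{kN}(x)=\gamma\langle x\rangle^{\gamma-2}\,2^{(k(x)-k-4)N}\qquad(1\le k\le k(x)).\tag{6.3}$$

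By Lemma 3.1, each $x\in\bar B_2$ gains at least $n/2$ times for some sign $\sigma$. Lemma 3.2(a) with $t_0=k(x)N$ gives
$$\Theta^\sigma(x)\ge e^{sn/5}\rho^8\,2^{-4N}\gamma\langle x\rangle^\gamma>8\langle x\rangle^\gamma.$$
So the functions $g^\sigma=-2\langle x\rangle^\gamma+\frac12\Theta^\sigma$ satisfy $g^\sigma\ge-3$ and $g^++g^->0$ on $\bar B_2$.

*The equation.* Choose a smooth $\psi$ and $0<\nu<2^{-2nN}\gamma/(10d)$ with
$$|\psi|\le4,\qquad -g^-+\nu\le\psi\le g^+-\nu\quad\text{on }\bar B_2.$$
Take $a$ and $u$ from Lemma 5.1 with $\chi\equiv1$. Then $|u|\le4$.

*Comparison.* We check the hypotheses of Lemma 5.2 at an arbitrary $x_0\in\bar B_2$, with $k_0=k(x_0)-2$. The ball $\mathcal B$ has radius $\rho^{k_0}\le\rho\langle x_0\rangle$. By (6.2), a quadratic $Q$ touches $f$ at $x_0$ on $\mathcal B$ with
$$\Delta Q\le-\tfrac12\gamma\langle x_0\rangle^{\gamma-2},\qquad\operatorname{osc}_{\mathcal B}Q\le\inf_{\mathcal B}\langle x\rangle^\gamma.$$
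In particular $m(Q)\ge\gamma/(10d)$. On $\mathcal B$ we have $|k(x)-k(x_0)|\le1$, so (6.3) gives
$$\sup_{\mathcal B}h_{k_0N}\le2^{1-N}\gamma\langle x_0\rangle^{\gamma-2}\le m(Q).$$
Suppose that $\Theta_t(z)\ne0$ for some $z\in\mathcal B$ and some $t$ in block $k$. By (3.3) there is $z'\in E_k$ with $|z-z'|\le\rho^k\le\rho^3\langle z'\rangle$. Then $|k(z')-k(x_0)|\le1$, so $k_0<k<k_0+n+3$. Thus (4.1) holds.

If $\sigma u-f-\Theta^\sigma$ had a nonnegative maximum, the point $\bar x$ of Lemma 5.2 would satisfy $\sigma u\ge g^\sigma\ge\sigma\psi+\nu$, contrary to that lemma. Hence
$$\sigma u<-\langle x\rangle^\gamma+\Theta^\sigma\quad\text{on }\bar B_2,\qquad\sigma=\pm.\tag{6.4}$$

*Conclusion.* Now let $k_0=k(0)-2$, and put
$$z^-=0,\qquad z^+=\frac12\sum_{k\ge k_0}\ell_{(k+1)N}\,\mathbf 1.$$
Both points lie in $B_{\rho^{k_0}}\subset B_\delta$. As shown above, $\Theta_t^\sigma$ vanishes on $B_{\rho^{k_0}}$ for $t\le k_0N$. Because $R^2$ is an even integer, all coordinates of $y_t^\sigma(z^\sigma)$ are within $R^{-2}$ of $\mathbb Z$ for every wide or final $t>k_0N$.

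Lemma 3.2(b) and (6.3) give $\Theta^\sigma(z^\sigma)\le\delta^\gamma/2$. By (6.4),
$$u(z^-)>\delta^\gamma/2,\qquad u(z^+)<-\delta^\gamma/2.$$
Together with (3.1), this proves Theorem C. ∎
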